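\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[A sum-of-squares barrier for every restricted isometry]{A sum-of-squares barrier\\for every restricted isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Random matrices satisfy the restricted isometry property (RIP) at sparsity levels nearly linear in the number of rows, and it is a long-standing problem to exhibit one such matrix.
We show that a broad class of proofs cannot do this, whichever matrix they are applied to.
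If $N\geq M^{1+\varepsilon}$, then no $M\times N$ matrix has a sum-of-squares proof of degree $M^c$ that it is RIP of order $M^{1-c}$, even if the proof may quote sign-free counting estimates at no cost.
When $N$ is a large power of $M$, the threshold drops to $M^{2/3+\varepsilon}$.
For matrices of nearly optimal coherence it drops further to $M^{1/2+\varepsilon}$, which is sharp.
\end{abstract}

\maketitle

\section{Introduction}

An explicit construction consists of a candidate object and a proof that the candidate works.
For Ramsey graphs, almost any candidate will do, and the difficulty lies in the proof.
Lauria, Pudl\'ak, R\"odl and Thapen~\cite{LauriaPRT:17} made this precise for one proof system: for \textit{every} Ramsey graph, resolution needs superpolynomially many steps to verify a natural encoding of the Ramsey property.
A theorem of this kind says that no amount of ingenuity in choosing the object can compensate for the method.

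This paper proves such a theorem for compressed sensing.
Recall that an $M\times N$ matrix $\Phi=[\varphi_1\cdots\varphi_N]$ has the \textit{$(K,\delta)$-restricted isometry property (RIP)} if all $K$-sparse vectors $z$ obey
\begin{equation*}
(1-\delta)\|z\|_2^2\leq\|\Phi z\|_2^2\leq(1+\delta)\|z\|_2^2.
\end{equation*}
This property guarantees stable recovery of sparse signals~\cite{Candes:08}, and random matrices have it with $M=O_\delta(K\log(N/K))$~\cite{BaraniukDDW:08}.
In 2007, Tao~\cite{Tao:07} asked for a deterministic construction of comparable quality.

The standard tool is the \textit{coherence}, the largest value of $|\langle\varphi_a,\varphi_b\rangle|/(\|\varphi_a\|_2\|\varphi_b\|_2)$ over $a\neq b$.
Together with Gershgorin's theorem, it reaches $K\approx M^{1/2}$~\cite{DeVore:07}.
Bourgain, Dilworth, Ford, Konyagin and Kutzarova~\cite{BourgainDFKK:11} raised the exponent slightly by finding cancellation in the Gram matrix.
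Very recently, K\"ummerle and Mixon~\cite{KummerleM:26} reached $K=M^{2/3-o(1)}$ using only the absolute values of the Gram matrix, and they showed that $2/3$ is the limit of such arguments.
In both of these constructions, $N$ is only slightly larger than $M$.

One might hope that a better matrix, analyzed with more attention to cancellation, would close the remaining gap.
To test this hope, we drop the requirement that the matrix be easy to find, and keep only the requirement that it be possible to verify:

\begin{problem}[Certified hay in a haystack]
\label{problem.certified}
Given $M$ and $N$, how large can $K$ be if some $M\times N$ matrix is to have both the $(K,\delta)$-restricted isometry property and a low-degree sum-of-squares proof of this fact?
\end{problem}

Section~2 reviews what is known about verifying RIP.
In Section~3, we define our certificates and state the main result (Theorem~\ref{thm.main}): at every polynomial aspect ratio, the answer to Problem~\ref{problem.certified} is smaller than $M$ by a power of $M$, and for large aspect ratios it is at most $M^{2/3+\varepsilon}$.
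Section~4 deduces this from a quantitative bound for incoherent systems (Theorem~\ref{thm.general}), which in turn rests on a construction of pseudoexpectations from arbitrary incoherent vectors (Theorem~\ref{thm.cube}).
These two theorems are proved in Sections~5 and~6.

\section{Prior work on certifying restricted isometries}

Most hardness results for RIP concern a matrix that someone else has chosen.
If an adversary chooses it, then deciding RIP is NP-hard~\cite{BandeiraDMS:13}, even approximately~\cite{Weed:18}.
If it is drawn at random, then certifying RIP of order $M^{1/2+\varepsilon}$ is hard under a planted dense subgraph hypothesis~\cite{WangBP:16}; see also~\cite{KoiranZ:14}.
For Gaussian matrices, the low-degree calculation in~\cite{DingKWB:21} predicts a running time exponential in roughly $K^2/M$.
There are unconditional sum-of-squares lower bounds for the closely related problem of sparse principal component analysis, in degree four~\cite{MaW:15} and in polynomial degree~\cite{PotechinR:20}.
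The latter uses pseudocalibration~\cite{BarakHKKMP:19}, which depends on the randomness of the instance.
None of these results prevents a designer from building a special matrix that is easy to verify.

A few sum-of-squares lower bounds apply to deterministic instances.
Mohanty, Raghavendra and Xu~\cite{MohantyRX:19} lift pseudomoments on the hypercube $\{\pm1\}^n$ from degree two to degree four, and Kunisky~\cite{Kunisky:20} lifts them to higher degree under incoherence hypotheses.
Kunisky and Yu~\cite{KuniskyY:22} treat cliques in the Paley graph in degree four.
Our Theorem~\ref{thm.cube} is in the same spirit, although it concerns sparse vectors and uses a different construction.

The closest results to ours are limitations that hold for every matrix.
Juditsky and Nemirovski~\cite{JuditskyN:11} showed that their efficiently verifiable condition for sparse recovery stops at $K=O(M^{1/2})$.
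K\"ummerle and Mixon~\cite{KummerleM:26} considered, for unit-norm columns, the quantity
\begin{equation*}
\Delta_K:=\max_{|S|\leq K}\big\|\,|\Phi_S^*\Phi_S-I|\,\big\|_{2\to2},
\end{equation*}
where the absolute value is entrywise, and proved that $\Delta_K\to0$ and $M/N\to0$ force $K=o(M^{2/3})$.
Each of these theorems addresses one particular estimate.
In a different direction, Gamarnik~\cite{Gamarnik:20} showed that certain explicit RIP matrices would yield explicit Ramsey colorings.

Finally, one can avoid verification by spending random bits.
Bandeira, Fickus, Mixon and Moreira~\cite{BandeiraFMM:16} obtain $M=O_\delta(K\log^2K\log N)$ from $O_\delta(K\log K\log N)$ bits by filling the matrix with consecutive Legendre symbols from a random starting point, and Rao~\cite{Rao:23} obtains the optimal $M$ from a similar number of bits.
It is conjectured in~\cite{BandeiraFMM:16} that the random starting point can be discarded.
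The present paper grew out of asking what a proof of such a statement could look like.

\section{Our approach}

Throughout, matrices are real; a complex matrix can be handled by stacking its real and imaginary parts.
Polynomials in the Boolean variables $x_1,\ldots,x_N$ are always reduced to multilinear form by the rule $x_a^2=x_a$.
We write $x^A:=\prod_{a\in A}x_a$ and $|x|:=\sum_ax_a$, and we call $\{x\in\{0,1\}^N:|x|=K\}$ the \textit{slice}.
For $f=\sum_Af_Ax^A$, put
\begin{equation*}
\|f\|_1:=\sum_A|f_A|,
\qquad
\|f\|_\sharp:=\max_{|U|\leq5K}\sum_{A\subseteq U}|f_A|.
\end{equation*}
Both are submultiplicative.
The second is the best bound for $f$ on sets of size at most $5K$ that can be obtained after discarding the signs of its coefficients.

\begin{definition}
\label{def.certificate}
A \textit{$(K,\Lambda)$-certificate of degree $d$} for $\Phi$ is an identity
\begin{equation}
\label{eq.certificate}
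\Lambda K-\|\Phi x\|_2^2=\sum_ip_i(x)^2\prod_{l=1}^{m_i}\Big(1+\frac1d-q_{il}(x)\Big),
\end{equation}
valid at every point of the slice, in which the sum is finite, $0\leq m_i\leq d$, all $p_i$ and $q_{il}$ have degree at most $d$, and $\|q_{il}\|_\sharp\leq1$.
\end{definition}

A certificate establishes only the upper RIP inequality, and only for vectors of zeros and ones, so it asks for less than a full proof of RIP.
The following arguments all produce certificates.
\begin{itemize}
\item[1.]
\textit{Sum-of-squares proofs.}
Take any degree-$2d$ sum-of-squares derivation of $\|\Phi z\|_2^2\leq\Lambda$ from the constraints $x_a^2=x_a$, $x_az_a=z_a$, $\|z\|_2^2=1$ and $|x|\leq K$ (or $|x|=K$).
Substituting $z=x/\sqrt K$ gives \eqref{eq.certificate} with every $m_i=0$.
Such proofs can make use of the signs in the Gram matrix.
\item[2.]
\textit{Extension from small sparsity.}
For unit-norm columns, RIP of order $d$ implies a bound at order $K$ by averaging over $d$-subsets~\cite{KoiranZ:14}.
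This is a certificate of degree $d$, because $x^A=(x^A)^2$.
\item[3.]
\textit{Counting lemmas.}
Any true upper bound on the number of edges, collisions, incidences or additive quadruples in sets of size $5K$ supplies an admissible $q_{il}$, however it was proved.
For example, taking $q=(\|\Phi x\|_2^2-|x|)/(5K\Delta_{5K})$ turns the argument of~\cite{KummerleM:26} into a certificate of degree two.
\end{itemize}
The definition also allows these ingredients to be multiplied together.
The factor $5$ is a convenience, since our result is insensitive to constant factors in $K$.

\begin{theorem}[Main Result]
\label{thm.main}
For every $\varepsilon\in(0,1/7)$ there are $c,C,M_0>0$ with the following property.
Let $M\geq M_0$, and let $\Phi$ be any $M\times N$ matrix satisfying $(K,1/2)$-RIP.
Assume one of the following:
\begin{itemize}
\item[(a)] $N\geq M^{1+\varepsilon}$ and $K\geq M^{1-c}$;
\item[(b)] $N\geq M^2$ and $K\geq M^{6/7+\varepsilon}$;
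\item[(c)] $N\geq M^C$ and $K\geq M^{2/3+\varepsilon}$;
\item[(d)] $N\geq M^C$, $K\geq M^{1/2+\varepsilon}$, and $\Phi$ has coherence at most $M^{-1/2+\varepsilon/2}$.
\end{itemize}
Then $\Phi$ has no $(K,\Lambda)$-certificate of degree $\lfloor M^c\rfloor$ with $\Lambda\leq M^c$.
\end{theorem}

The true bound for these matrices is $\Lambda=3/2$, so certificates miss it by a power of $M$.
By (a), when $K$ is a fixed power $N^\alpha$ with $0<\alpha<1$, no solution of Tao's problem with $M=K^{1+o(1)}$ can be verified in this way.
By (c), the $2/3$ barrier of~\cite{KummerleM:26} persists for wide matrices when we add all of the cancellation that sums of squares of polynomial degree can detect.
Part (d) is sharp: for every $C$ there are matrices with $M^C$ columns and coherence $O_C(M^{-1/2})$~\cite{DeVore:07}, and Gershgorin certifies them up to $K\approx M^{1/2}$.

In particular, in the regime $K=N^\alpha$, no choice of prime or starting point gives the Legendre matrices of~\cite{BandeiraFMM:16} a low-degree proof of RIP.
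(The conjecture in that paper does need some restriction on the prime.
If $p\equiv1\bmod 8(MN)!$, then quadratic reciprocity makes all entries of the unseeded matrix equal.)

To prove Theorem~\ref{thm.main}, we imitate a random $K$-set whose columns all lean in a common direction:
\begin{itemize}
\item[1.]
Use RIP to pass to a large set of incoherent columns.
\item[2.]
Draw a Gaussian vector $w$, and select column $a$ independently with ``probability'' $\lambda_a$, a polynomial in $\langle\varphi_a,w\rangle$.
The dependence on $w$ must be so strong that $\lambda_a$ can be negative.
\item[3.]
Add to $w$ a few rare, long jumps in the directions of the columns.
A low-degree nonnegative polynomial that concentrates on the event $\lambda_a<0$ must then be large after a jump in direction $\varphi_a$, and this restores positivity.
\end{itemize}
The third step is the main new ingredient.
It resembles the moment corrections used in statistical query lower bounds~\cite{DiakonikolasKS:17}, and it lets us avoid graph matrices and any randomness in $\Phi$.

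The theorem has limits.
It is a statement about proofs: it neither solves Tao's problem nor excludes a solution by other means, and we do not claim that every known argument can be put in the form \eqref{eq.certificate}.
It concerns the upper RIP inequality, so it does not obstruct recovery guarantees that avoid this inequality.
It also requires a polynomial aspect ratio, and the exponent $c$ is small.
Finally, the gap between (c) and (d) remains:

\begin{problem}
Fix $\varepsilon>0$ and let $C$ be large.
Is there a $(K,1/2)$-RIP matrix with $N=M^C$ and $K\geq M^{1/2+\varepsilon}$ that has a $(K,O(1))$-certificate of bounded degree, for arbitrarily large $M$?
\end{problem}

\section{The main result}

We derive Theorem~\ref{thm.main} from the following bound, which does not assume RIP.
Logarithms are natural, and we have made no attempt to optimize the powers of $d$.

\begin{theorem}
\label{thm.general}
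For every integer $k\geq1$ there is $d_0$ for which the following holds.
Let $\Phi$ be an $M\times2n$ matrix with $1/2\leq\|\varphi_a\|_2^2\leq3/2$ for all $a$, whose first $n$ columns have coherence at most $\mu$.
Suppose that integers $d\geq\max\{d_0,\log(2n+1)\}$ and $K\geq d^{10}$ and a real number $\theta\geq1$ satisfy
\begin{equation}
\label{eq.hypotheses}
\theta^kK\leq d^{-18}n,
\qquad
\theta\mu K^{1/(k+1)}\leq d^{-81}.
\end{equation}
If $\Phi$ has a $(K,\Lambda)$-certificate of degree $d$, then $\Lambda\geq2^{-16}\theta K/M-3$.
\end{theorem}

To interpret this, take $k$ large, $n$ a large power of $M$, and $\mu\approx M^{-1/2}$.
The conclusion is then $\Lambda\gtrsim K/\sqrt M$, up to small powers, which is the value that Gershgorin certifies.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
RIP gives $K\leq M$ and $1/2\leq\|\varphi_a\|_2^2\leq3/2$.
Put $\psi_a:=\varphi_a/\|\varphi_a\|_2$.
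A certificate for $\Phi$ restricts to a certificate for any submatrix with at least $K$ columns, by setting the other variables to zero.
We therefore look for a submatrix to which Theorem~\ref{thm.general} applies.

Suppose $3/K\leq\mu^2\leq1$, and join $a\neq b$ by an edge if $|\langle\psi_a,\psi_b\rangle|>\mu$.
If $S$ is a nonempty set of at most $K$ neighbors of $a$, then
\begin{equation*}
|S|\mu^2<\sum_{b\in S}\langle\psi_a,\psi_b\rangle^2\leq2\|\Phi_S\|_{2\to2}^2\leq3.
\end{equation*}
Thus $|S|=K$ is impossible, and all degrees are less than $3/\mu^2$.
Greedy selection now gives at least $N\mu^2/4$ columns of coherence at most $\mu$.

Next, suppose $N\geq M^A$ and $K\geq M^\beta$ for fixed $A$ and $0<\beta\leq1$.
We take
\begin{equation*}
\mu=M^{-\nu},\qquad n=\lfloor M^\alpha\rfloor,\qquad\theta=M^{1+2c}/K,\qquad d=\lfloor M^c\rfloor.
\end{equation*}
The left-hand sides in \eqref{eq.hypotheses} are nonincreasing in $K$.
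Hence the numerical hypotheses of Theorem~\ref{thm.general} hold for every sufficiently small $c$ and all large $M$, provided
\begin{equation}
\label{eq.exponents}
\alpha>\alpha_0:=\beta+k(1-\beta),
\qquad
\nu>\nu_0:=1-\frac{k\beta}{k+1}.
\end{equation}
The previous paragraph supplies $n$ columns of coherence at most $\mu$, with at least $n$ more to spare, if $2\nu<\beta$ and $\alpha+2\nu<A$.
All of these requirements can be met as soon as
\begin{equation}
\label{eq.criterion}
2\nu_0<\beta,
\qquad
\alpha_0+2\nu_0<A.
\end{equation}
In that case, Theorem~\ref{thm.general} gives $\Lambda\geq2^{-16}M^{2c}-3>M^c$.

For (a), choose $k$ with $2/(k+1)<\varepsilon$.
Then \eqref{eq.criterion} holds with $A=1+\varepsilon$ at $\beta=1$, and therefore at some $\beta<1$; we take $c\leq1-\beta$.
For (b), take $k=2$ and $A=2$, so that both inequalities in \eqref{eq.criterion} read $\beta>6/7$.
For (c), take $\beta=2/3+\varepsilon$.
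The first inequality holds for large $k$, and then the second holds for large $A$.
For (d), no selection of columns is needed: with $\beta=1/2+\varepsilon$ and $\nu=1/2-\varepsilon/2$, condition \eqref{eq.exponents} holds once $k$, and then $\alpha$, is large enough, and we take $C>\alpha$.
\end{proof}

The substance of Theorem~\ref{thm.general} is the next result.
It produces a functional that behaves like expectation over a random set of density $\rho$, and whose covariance dominates a multiple of a prescribed Gram matrix.

\begin{theorem}
\label{thm.cube}
For every integer $k\geq1$ there is $D_0$ for which the following holds.
Let $v_1,\ldots,v_n\in\R^M$ satisfy $\|v_a\|_2^2=\theta\geq1$ and $|\langle v_a,v_b\rangle|\leq\eta$ for $a\neq b$.
Suppose that $\rho\geq1/n$ and an integer $D\geq\max\{D_0,\log n\}$ satisfy
\begin{equation*}
\rho\theta^k\leq D^{-2},
\qquad
\eta(\rho n)^{1/(k+1)}\leq D^{-9}.
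\end{equation*}
Then there is a linear functional $\cE$ on polynomials in Boolean variables $s_1,\ldots,s_n$ such that $\cE[1]=1$ and
\begin{itemize}
\item[(i)] $\cE[p^2]\geq0$ whenever $\deg p\leq D$;
\item[(ii)] $|\cE[s^S]|\leq2(2\rho)^{|S|}$ whenever $|S|\leq2D$;
\item[(iii)] $\cE[(\ell_0+\sum_a\ell_as_a)^2]\geq\frac{\rho^2}{32}\|\sum_a\ell_av_a\|_2^2$ for all real $\ell_0,\ldots,\ell_n$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{thm.general}}

We will move the functional of Theorem~\ref{thm.cube} to the slice and apply it to \eqref{eq.certificate}.
This uses three classical facts.
Write $(t)_j:=t(t-1)\cdots(t-j+1)$.

\begin{proposition}
\label{prop.classical}
\
\begin{itemize}
\item[(a)]
\textup{(Grigoriev~\cite{Grigoriev:01})}
For integers $E\leq n/2$, let $G(t)$ be the matrix indexed by subsets $J,J'$ of an $n$-set with $|J|,|J'|\leq E$, with entries $(t)_{|J\cup J'|}/(n)_{|J\cup J'|}$.
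Then $G(t)$ is positive semidefinite for every real $t\in[E,n-E]$.
\item[(b)]
\textup{(See~\cite{ChoiLR:80})}
A real symmetric matrix polynomial in one variable $u$ that has degree at most $2r$ and is positive semidefinite for all $u\in\R$ equals $B(u)^\top B(u)$ for some rectangular matrix polynomial $B$ of degree at most $r$.
\item[(c)]
\textup{(See~\cite{Wilson:82})}
For $m\leq\min\{K,N-K\}$, let $W$ be the inclusion matrix of $m$-subsets versus $K$-subsets of an $N$-set.
The eigenvalues of $WW^\top$ are $\binom{K-j}{m-j}\binom{N-m-j}{K-m}$ for $0\leq j\leq m$.
\end{itemize}
\end{proposition}

We begin with a consequence of (c).
Let $\E_{\mathrm{sl}}$ denote the average over the slice, and suppose $\deg f\leq m\leq\min\{K,N-K\}$.
Repeated use of the identity $(|x|-K)x^A=\sum_{b\notin A}x^{A\cup\{b\}}-(K-|A|)x^A$ gives
\begin{equation}
\label{eq.homogenize}
f=f_0+(|x|-K)f_1,
\end{equation}
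where $\deg f_1<m$ and every monomial of $f_0$ has degree exactly $m$.
The least eigenvalue in (c) is $\binom{N-2m}{K-m}\geq N^{-2m}\binom NK$, so Cauchy--Schwarz gives
\begin{equation}
\label{eq.coefficients}
\|f_0\|_1^2\leq N^{3m}\,\E_{\mathrm{sl}}f^2.
\end{equation}

Now put $N=2n$, $E=d^7$, $D=d^9$ and $\rho=K/(16n)$.
We take $d_0$ large, so that $K\geq48D$ and $n\geq10K$.
For $a\leq n$, let $\psi_a=\varphi_a/\|\varphi_a\|_2$ and $v_a=\sqrt\theta\,\psi_a$.
By \eqref{eq.hypotheses}, Theorem~\ref{thm.cube} applies with $\eta=\theta\mu$; let $\cE$ be the resulting functional.
If we give $s^S$ the weight $(2\rho)^{|S|}$, then multiplying a monomial of degree at most $2D$ by $|s|$ multiplies the total weight by at most $2D+2\rho n\leq K/6$.
Thus (ii) implies
\begin{equation}
\label{eq.size moments}
\big|\cE[s^A|s|^j]\big|\leq2(2\rho)^{|A|}(K/6)^j
\qquad\text{for }|A|+j\leq2D.
\end{equation}

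\medskip
\noindent\textbf{Step 1: A functional on the slice.}
Write $x=(s,y)$, where $s$ and $y$ each have $n$ coordinates.
We let $y$ imitate a uniformly random set of size $t:=K-|s|$ by defining
\begin{equation*}
\cF[s^Ay^J]:=\cE\big[s^A\,(t)_{|J|}\big]/(n)_{|J|}
\qquad\text{for }|A|+|J|\leq2D.
\end{equation*}
Clearly $\cF[1]=1$.
The identity
\begin{equation*}
j\frac{(t)_j}{(n)_j}+(n-j)\frac{(t)_{j+1}}{(n)_{j+1}}=t\frac{(t)_j}{(n)_j}
\end{equation*}
shows that $\cF[(|x|-K)f_1]=0$ whenever $\deg f_1<2D$.
By \eqref{eq.homogenize} and \eqref{eq.coefficients}, it follows that $\cF[f]$ depends only on the values of $f$ on the slice.

By \eqref{eq.size moments}, we have
\begin{equation*}
|\cF[s^Ay^J]|\leq2(2\rho)^{|A|}(7K/6)^{|J|}/(n)_{|J|}\leq2(2K/n)^{|A|+|J|}.
\end{equation*}
On the other hand, a uniformly random set $U$ of $5K$ coordinates contains a given set of size $j\leq K$ with probability $(5K)_j/(2n)_j\geq(2K/n)^j$.
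Therefore
\begin{equation}
\label{eq.sharp continuity}
|\cF[f]|\leq2\,\E\sum_{S\subseteq U}|f_S|\leq2\|f\|_\sharp
\qquad\text{for }\deg f\leq2D.
\end{equation}

\medskip
\noindent\textbf{Step 2: Approximate positivity.}
We claim that
\begin{equation}
\label{eq.approximate positivity}
\cF[p^2]\geq-e^{-D}\|p\|_\sharp^2
\qquad\text{for }\deg p\leq E.
\end{equation}
Write $p=\sum_Jp_J(s)y^J$, and let $\mathbf p$ be the vector with entries $p_J(s)$.
Then $\cF[p^2]=\cE[\mathbf p^\top G(K-|s|)\mathbf p]$, with $G$ as in Proposition~\ref{prop.classical}(a).
If $|u|\leq K/2$, then $G(K-u)$ is positive semidefinite.
If $|u|>K/2$, then $|K-u-i|/(n-i)\leq2|u|/K$ for $0\leq i<2E$, so the entries of $G(K-u)$ are at most $(2u/K)^{2E}$ in absolute value.
With $r:=D-E\geq E$, it follows that
\begin{equation*}
G(K-u)+(n+1)^E(2u/K)^{2r}I
\end{equation*}
is positive semidefinite for all real $u$.
Factor it as $B(u)^\top B(u)$.
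The entries of $B(|s|)\mathbf p$ have degree at most $D$, so (i) and \eqref{eq.size moments} give
\begin{equation*}
\cF[p^2]\geq-(n+1)^E\sum_J\cE\big[(2|s|/K)^{2r}p_J^2\big]\geq-2(n+1)^E9^{-r}\|p\|_1^2.
\end{equation*}
Each coefficient of $p$ is at most $\|p\|_\sharp$ in absolute value, so $\|p\|_1\leq(2n+1)^E\|p\|_\sharp$.
Since $2n+1\leq e^d$ and $2e^{3dE}9^{-r}\leq e^{-D}$ for large $d$, the claim follows.

\medskip
\noindent\textbf{Step 3: The value of $\cF[\|\Phi x\|_2^2]$.}
Let $\bar\varphi$ be the mean of the last $n$ columns, and let $\sigma^2\leq3/2$ be their mean squared distance from $\bar\varphi$.
The variance formula for sampling $t$ columns without replacement is a polynomial identity in $t$, and so
\begin{equation*}
\cF\big[\|\Phi x\|_2^2\big]
=\cE\Big[\Big\|K\bar\varphi+\sum_{a\leq n}s_a(\varphi_a-\bar\varphi)\Big\|_2^2\Big]+\frac{\sigma^2}{n-1}\cE[t(n-t)].
\end{equation*}
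By \eqref{eq.size moments}, the last term is at least $-5K$.
Applying (iii) to each of the $M$ coordinates, the first term is at least $\frac{\rho^2\theta}{32}\|H\|_F^2$, where $H:=\sum_{a\leq n}(\varphi_a-\bar\varphi)\psi_a^\top$.
Since $\mu\leq d^{-81}$, we have
\begin{equation*}
\operatorname{tr}H=\sum_{a\leq n}\|\varphi_a\|_2-\Big\langle\bar\varphi,\sum_{a\leq n}\psi_a\Big\rangle
\geq\frac n{\sqrt2}-\sqrt{\tfrac32(n+n^2\mu)}\geq\frac n2.
\end{equation*}
As $H$ is $M\times M$, this gives $\|H\|_F^2\geq n^2/(4M)$, and hence
\begin{equation}
\label{eq.value}
\cF\big[\|\Phi x\|_2^2\big]\geq2^{-15}\theta K^2/M-5K.
\end{equation}

\medskip
\noindent\textbf{Step 4: Applying $\cF$ to a certificate.}
Suppose \eqref{eq.certificate} holds.
By \eqref{eq.homogenize}, we may assume each $p_i$ is homogeneous of degree $d$.
As in~\cite{RaghavendraW:17}, we bound the coefficients of the certificate by averaging it over true solutions.
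Each factor $1+1/d-q_{il}$ is at least $1/d$ on the slice, so $\sum_i\E_{\mathrm{sl}}p_i^2\leq d^d\Lambda K$.
By \eqref{eq.coefficients},
\begin{equation}
\label{eq.certificate size}
\sum_i\|p_i\|_\sharp^2\leq(2n)^{3d}d^d\Lambda K\leq e^{4d^2}\Lambda K.
\end{equation}

Next we replace each factor by a square.
Put $b=1+1/d$, and let $h(u)$ be the Taylor polynomial of degree $d^4$ for $\sqrt{b-u}$ at $0$.
The Taylor coefficients of $\sqrt{1-u}$ have absolute sum $2$, and $h(u)^2-(b-u)$ has no terms of degree at most $d^4$.
Thus $\|q\|_\sharp\leq1$ implies
\begin{equation*}
\|h(q)\|_\sharp\leq2\sqrt b\leq3,
\qquad
\|h(q)^2-(b-q)\|_\sharp\leq4b\cdot b^{-d^4}\leq8e^{-d^3/2}.
\end{equation*}
The polynomial $\tilde p_i:=p_i\prod_lh(q_{il})$ has degree at most $d+d^6\leq E$, and $\|\tilde p_i\|_\sharp\leq3^d\|p_i\|_\sharp$.
By telescoping, $\tilde p_i^2$ differs from the $i$th term of \eqref{eq.certificate} by at most $d\,9^de^{-d^3/2}\|p_i\|_\sharp^2$ in $\|\cdot\|_\sharp$.
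By \eqref{eq.sharp continuity} and \eqref{eq.approximate positivity}, the value of $\cF$ on that term is therefore at least $-e^{-d^3/3}\|p_i\|_\sharp^2$.
Summing over $i$ and using \eqref{eq.certificate size}, we obtain
\begin{equation*}
\Lambda K-\cF\big[\|\Phi x\|_2^2\big]\geq-\Lambda K.
\end{equation*}
Together with \eqref{eq.value}, this proves Theorem~\ref{thm.general}.
\qed

\section{Proof of Theorem~\ref{thm.cube}}

Throughout this section, $D$ is large in terms of $k$.
Put $T:=D^4(\rho n)^{1/(k+1)}$, so that
\begin{equation}
\label{eq.T}
T\geq D^4,
\qquad
T\eta\leq D^{-5}.
\end{equation}
For a univariate polynomial $R$, define $\widehat R(u):=\E R(u+\sqrt\theta\gamma)$, where $\gamma$ is a standard Gaussian.
With $\mathrm{He}_j$ denoting the monic Hermite polynomials, set
\begin{equation*}
P(u):=\sum_{j=0}^k\frac{\theta^{j/2}\,\mathrm{He}_j(u/\sqrt\theta)}{(j+1)!},
\qquad\text{so that}\qquad
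\widehat P(u)=\sum_{j=0}^k\frac{u^j}{(j+1)!}.
\end{equation*}
Writing $\partial$ for differentiation, this choice ensures that
\begin{equation}
\label{eq.quadrature}
\big(\widehat P(\partial)f\big)(0)=\int_0^1f(\tau)\,d\tau
\qquad\text{for }\deg f\leq k.
\end{equation}

We now draw three independent families of random variables: a standard Gaussian vector $g\in\R^M$, independent indicators $\xi_1,\ldots,\xi_n$ of mean $1/n$, and independent $t_1,\ldots,t_n$ uniform on $[0,T]$.
We say that $a$ \textit{jumps} if $\xi_a=1$.
The number $Z$ of jumps satisfies $\E e^{\alpha Z}\leq\exp(e^\alpha-1)$ for $\alpha\geq0$.
Define
\begin{equation*}
w:=g+\sum_{a=1}^n\xi_at_av_a,
\qquad
\lambda_a:=
\begin{cases}
1/2&\text{if $a$ jumps},\\
\rho P(\langle v_a,w\rangle)&\text{otherwise}.
\end{cases}
\end{equation*}
Our functional is $\cE:=\frac12(\cE_0+\cE_1)$, where
\begin{equation*}
\cE_0[s^S]:=\E\prod_{a\in S}\lambda_a,
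\qquad
\cE_1[s^S]:=\rho^{|S|}.
\end{equation*}
The only role of $\cE_1$ is to absorb a very small error.

For a multilinear $p$, let $\partial_Cp$ denote its mixed partial derivative in the variables indexed by $C$.
Note that $\partial_Cp$ does not involve those variables.
For any real vector $\lambda$, we have $p(s)=\sum_C\partial_Cp(\lambda)\prod_{a\in C}(s_a-\lambda_a)$.
The functional $s^S\mapsto\prod_{a\in S}\lambda_a$ factors over the coordinates, and it sends $s_a-\lambda_a$ to $0$ and $(s_a-\lambda_a)^2$ to $\lambda_a(1-\lambda_a)$.
Hence
\begin{equation}
\label{eq.parseval}
\cE_0[p^2]=\sum_{|C|\leq\deg p}\E\Big[\big(\partial_Cp(\lambda)\big)^2\prod_{a\in C}\lambda_a(1-\lambda_a)\Big].
\end{equation}
We will show that each term is nonnegative apart from the contribution of a rare event.
The first lemma converts multiplication by the weights into differentiation.

\begin{lemma}
\label{lem.gaussian}
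Given $J\subseteq\{1,\ldots,n\}$ and $z\in\R^M$, define numbers $c_j$ for $j\in\{0,1,2,\ldots\}^J$ by
\begin{equation*}
\sum_jc_j\prod_{a\in J}\alpha_a^{j_a}
=\exp\Big(\sum_{\substack{a,b\in J\\a<b}}\langle v_a,v_b\rangle\alpha_a\alpha_b+\sum_{a\in J}\langle v_a,z\rangle\alpha_a\Big).
\end{equation*}
Let $R$ be a univariate polynomial, let $F$ be a polynomial on $\R^M$, and put $f(\tau):=\E F(g+z+\sum_{a\in J}\tau_av_a)$.
Then
\begin{equation*}
\E\Big[F(g+z)\prod_{a\in J}R(\langle v_a,g+z\rangle)\Big]
=\sum_jc_j\Big(\prod_{a\in J}\widehat R^{(j_a)}(\partial_{\tau_a})\,f\Big)(0),
\end{equation*}
where $\widehat R^{(i)}$ is the $i$th derivative of $\widehat R$.
\end{lemma}

\begin{proof}
Allow a different function $R_a$ for each $a$, and first take $R_a(u)=e^{\alpha_au}$.
With $v:=\sum_a\alpha_av_a$, shifting the Gaussian shows that the left-hand side equals $\exp(\langle v,z\rangle+\|v\|_2^2/2)f(\alpha)$.
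The right-hand side has the same value, since $\widehat R_a^{(i)}(u)=\alpha_a^ie^{\theta\alpha_a^2/2}e^{\alpha_au}$ and $e^{\alpha_a\partial}$ is translation by $\alpha_a$.
Comparing Taylor coefficients in $\alpha$ gives the identity for monomials $R_a$, and linearity gives the rest.
\end{proof}

The second lemma converts differentiation into integration against a bounded density.
Let $\Omega$ be the disjoint union of a \textit{short interval} $[0,1]$ and a \textit{long interval} $[0,T]$.
Let $\pi$ be the measure on $\Omega$ that is uniform on each interval, with total mass $1$ on the short one and
\begin{equation*}
\kappa:=\frac1{4(n-1)\rho}
\end{equation*}
on the long one.
For a univariate polynomial $r$, we again write $\|r\|_1$ for the absolute sum of its coefficients.

\begin{lemma}
\label{lem.density}
There is a linear map $\Gamma$ from polynomials $r$ of degree at most $2k$ to bounded functions on $\Omega$ such that
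\begin{equation*}
\big(r(\partial)f\big)(0)=\int_\Omega f\cdot\Gamma r\,d\pi
\qquad\text{for }\deg f\leq2kD.
\end{equation*}
On the short interval, $\Gamma\widehat P=1$ and $|\Gamma r|=O_k(\|r\|_1)$.
On the long interval, $|\Gamma r|=O_k(D^{-2}\|r\|_1)$.
\end{lemma}

\begin{proof}
On the short interval, let $\Gamma r$ be the unique polynomial of degree at most $k$ for which
\begin{equation*}
L_r(f):=\big(r(\partial)f\big)(0)-\int_0^1f\cdot\Gamma r\,d\tau
\end{equation*}
vanishes whenever $\deg f\leq k$.
This linear map depends only on $k$, which gives the stated bound, and \eqref{eq.quadrature} gives $\Gamma\widehat P=1$.

Now let $\deg f\leq m:=2kD$, and let $\|\cdot\|_\infty$ be the supremum norm on $[0,T]$.
Subtracting from $f$ its Taylor polynomial of degree $k$ does not change $L_r(f)$, and so
\begin{equation*}
|L_r(f)|\leq O_k(\|r\|_1)\max_{k<j\leq2k}\|f^{(j)}\|_\infty.
\end{equation*}
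Markov's inequality for polynomials states that $\|f'\|_\infty\leq(2m^2/T)\|f\|_\infty$, and $2m^2/T\leq1$ by \eqref{eq.T}.
It also implies that $|f|\geq\|f\|_\infty/2$ on an interval of length $T/(4m^2)$.
Thus $\|f\|_\infty\leq8m^2\kappa^{-1}\int_{\mathrm{long}}|f|\,d\pi$, and
\begin{equation*}
|L_r(f)|
\leq O_k(\|r\|_1)\Big(\frac{D^2}T\Big)^{k+1}D^2\rho n\int_{\mathrm{long}}|f|\,d\pi
=O_k(D^{-2k}\|r\|_1)\int_{\mathrm{long}}|f|\,d\pi.
\end{equation*}
By the Hahn--Banach theorem, $L_r$ is given on these $f$ by integration against a function of size $O_k(D^{-2}\|r\|_1)$ on the long interval.
Choose such a function for each monomial $r$, and extend linearly.
\end{proof}

The density in Lemma~\ref{lem.density} may be negative on the long interval, but it is small there.
We chose $\kappa$ so that a jump contributes density exactly $1$ on the same interval.
This leads to the key lemma.

\begin{lemma}
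\label{lem.positive}
Let $|C|\leq D$, and fix values of $(\xi_b,t_b)_{b\notin C}$ with at most $D^3$ jumps.
If $F$ is a nonnegative polynomial on $\R^M$ of degree at most $2kD$, then the conditional expectation of $F(w)\prod_{a\in C}\lambda_a(1-\lambda_a)$ is nonnegative.
\end{lemma}

\begin{proof}
Put $Q:=P-\rho P^2$.
Then $\lambda_a(1-\lambda_a)$ equals $1/4$ if $a$ jumps, and $\rho Q(\langle v_a,w\rangle)$ otherwise.
Parseval's identity in the Hermite basis gives $\widehat{P^2}=\sum_{i=0}^k\theta^i(\widehat P^{(i)})^2/i!$, and so
\begin{equation*}
\|\widehat Q-\widehat P\|_1=O_k(\rho\theta^k)=O_k(D^{-2}).
\end{equation*}
By Lemma~\ref{lem.density}, there are $1\leq B=O_k(1)$ and $\zeta=O_k(D^{-2})$ such that
\begin{equation}
\label{eq.density bounds}
\begin{aligned}
&|\Gamma\widehat Q-1|\leq\zeta\ \text{ and }\ |\Gamma\widehat Q^{(i)}|\leq B^i\ \text{ for }i\geq1&&\text{on the short interval},\\
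&|\Gamma\widehat Q^{(i)}|\leq\zeta\ \text{ for }i\geq0&&\text{on the long interval}.
\end{aligned}
\end{equation}

Let $z_0:=\sum_{b\notin C}\xi_bt_bv_b$ and
\begin{equation*}
f(\tau):=\E F\Big(g+z_0+\sum_{a\in C}\tau_av_a\Big),
\qquad\tau\in\R^C.
\end{equation*}
This is a nonnegative polynomial of degree at most $2kD$.
Condition further on the set $A\subseteq C$ of indices that jump, and on their amplitudes $\tau_A$.
Apply Lemma~\ref{lem.gaussian} with $R=Q$, $J=C\setminus A$ and $z=z_0+\sum_{a\in A}\tau_av_a$, and denote its coefficients by $c_j(A,\tau_A)$.
No index in $J$ jumps, so $|\langle v_a,z\rangle|\leq2D^3T\eta$ for $a\in J$.
Hence $c_0=1$, and by \eqref{eq.T},
\begin{equation}
\label{eq.crosstalk}
\sum_j|c_j(A,\tau_A)|\,B^{\sum_aj_a}\leq e^\omega,
\qquad
\omega:=B^2D^2\eta+2BD^4T\eta=O_k(1/D).
\end{equation}

Next, apply Lemma~\ref{lem.density} in each variable indexed by $J$.
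Each index in $J$ carries the scalar factor $(1-1/n)\rho$, while each index in $A$ carries the factor $1/(4n)=(1-1/n)\rho\kappa$.
The conditional expectation in the statement is therefore
\begin{equation*}
\big((1-1/n)\rho\big)^{|C|}\int_{\Omega^C}f(\tau)\,\Psi(\tau)\,d\pi^{\otimes C}(\tau),
\end{equation*}
where, with $A_\tau$ denoting the set of coordinates of $\tau$ that lie in the long interval,
\begin{equation*}
\Psi(\tau):=\sum_{A\subseteq A_\tau}\sum_jc_j(A,\tau_A)\prod_{a\in C\setminus A}\big(\Gamma\widehat Q^{(j_a)}\big)(\tau_a).
\end{equation*}

It suffices to show that $\Psi\geq0$, for which we use \eqref{eq.density bounds} and \eqref{eq.crosstalk}.
The term with $A=A_\tau$ and $j=0$ is at least $(1-\zeta)^D$.
The other terms with $A=A_\tau$ have total absolute value at most $(1+\zeta)^D(e^\omega-1)$.
A proper subset $A$ of $A_\tau$ contributes at most $e^\omega(1+\zeta)^D\zeta^{|A_\tau\setminus A|}$ in absolute value.
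Altogether,
\begin{equation*}
\Psi(\tau)\geq(1-\zeta)^D-(1+\zeta)^D(e^\omega-1)-e^\omega(1+\zeta)^D\big((1+\zeta)^D-1\big)=1-O_k(1/D),
\end{equation*}
which is positive for large $D$.
\end{proof}

We can now verify the three properties of $\cE$.

\medskip
\noindent\textbf{Property (i).}
Let $\deg p\leq D$.
Once $(\xi_b,t_b)_{b\notin C}$ is fixed, $(\partial_Cp(\lambda))^2$ is a nonnegative polynomial in $w$ of degree at most $2kD$, because it involves only the $\lambda_b$ with $b\notin C$.
By Lemma~\ref{lem.positive}, the outcomes with at most $D^3$ jumps outside $C$ make a nonnegative total contribution to the corresponding term of \eqref{eq.parseval}.
All other outcomes have $Z>D^3$.
With $Y:=1+\max_a|\lambda_a|$, each integrand in \eqref{eq.parseval} is at most $\|p\|_1^2Y^{2D}$ in absolute value.
Keeping the term $C=\emptyset$, we get
\begin{equation*}
\cE_0[p^2]\geq\E\big[p(\lambda)^2\big]-(n+1)^D\|p\|_1^2\,\E\big[Y^{2D}\mathbf 1_{Z>D^3}\big].
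\end{equation*}

If $a$ does not jump, then $|\langle v_a,w\rangle|\leq\sqrt\theta|\gamma_a|+Z$, where $\gamma_a:=\langle v_a,g\rangle/\sqrt\theta$ is a standard Gaussian.
Since $\rho\theta^{k/2}\leq1$, it follows that $Y\leq O_k(1)\max_a(1+|\gamma_a|+Z)^k$.
The variables $1+|\gamma_a|+Z$ have bounded exponential moments, and so $\E Y^{4D}\leq n\cdot O_k(D)^{4kD}\leq e^{D^2}$.
Also, $\operatorname{Pr}[Z>D^3]\leq e^{2-D^3}$.
Cauchy--Schwarz and $\log n\leq D$ now give
\begin{equation*}
\cE_0[p^2]\geq\E\big[p(\lambda)^2\big]-e^{-D^3/3}\|p\|_1^2.
\end{equation*}

For $\cE_1$, expand $p=\sum_{|C|\leq D}b_C\prod_{a\in C}(s_a-\rho)$.
Then $\|p\|_1\leq2^D\sum_C|b_C|$, and since $1/n\leq\rho\leq1/2$,
\begin{equation*}
\cE_1[p^2]=\sum_Cb_C^2\big(\rho(1-\rho)\big)^{|C|}\geq\Big(\frac\rho{8(n+1)}\Big)^D\|p\|_1^2\geq e^{-3D^2}\|p\|_1^2.
\end{equation*}
Averaging the last two displays proves (i) in the stronger form
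\begin{equation}
\label{eq.strong positivity}
\cE[p^2]\geq\tfrac12\E\big[p(\lambda)^2\big].
\end{equation}

\medskip
\noindent\textbf{Property (ii).}
Let $|S|\leq2D$, and condition on all of the jumps and their amplitudes.
Let $J$ be the set of indices in $S$ that do not jump, and let $Z'$ count the jumps outside $S$.
Every derivative of $\widehat P$ at $0$ lies in $[0,1]$.
Thus Lemma~\ref{lem.gaussian} with $R=P$ and $F=1$ gives
\begin{equation*}
\Big|\E_g\prod_{a\in J}P(\langle v_a,w\rangle)\Big|\leq\sum_j|c_j|\leq\exp\big(2D^2\eta+2D(2D+Z')T\eta\big).
\end{equation*}
The right-hand side is independent of $(\xi_a)_{a\in S}$, and by \eqref{eq.T} its mean is at most $2$.
Summing over the possible sets $J$ gives $|\cE_0[s^S]|\leq2(\rho+1/n)^{|S|}\leq2(2\rho)^{|S|}$.
The same bound is immediate for $\cE_1$.

\medskip
\noindent\textbf{Property (iii).}
Apply \eqref{eq.strong positivity} to $p=\ell_0+\sum_a\ell_as_a$.
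With probability $(1-1/n)^n\geq1/4$ there are no jumps, and then $p(\lambda)$ equals
\begin{equation*}
X:=\ell_0+\rho\sum_a\ell_aP(\langle v_a,g\rangle).
\end{equation*}
Gaussian integration by parts gives $\E[P(\langle v_a,g\rangle)g]=\widehat P'(0)v_a=v_a/2$.
By Bessel's inequality,
\begin{equation*}
\cE[p^2]\geq\frac18\E X^2\geq\frac18\big\|\E[Xg]\big\|_2^2=\frac{\rho^2}{32}\Big\|\sum_a\ell_av_a\Big\|_2^2.
\end{equation*}
This completes the proof of Theorem~\ref{thm.cube}.
\qed

\begin{thebibliography}{99}

\bibitem{BandeiraDMS:13}
A.~S.~Bandeira, E.~Dobriban, D.~G.~Mixon, W.~F.~Sawin,
Certifying the restricted isometry property is hard,
IEEE Trans.\ Inform.\ Theory 59 (2013).

\bibitem{BandeiraFMM:16}
A.~S.~Bandeira, M.~Fickus, D.~G.~Mixon, J.~Moreira,
Derandomizing restricted isometries via the Legendre symbol,
arXiv:1406.4089.

\bibitem{BarakHKKMP:19}
B.~Barak, S.~Hopkins, J.~Kelner, P.~K.~Kothari, A.~Moitra, A.~Potechin,
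A nearly tight sum-of-squares lower bound for the planted clique problem,
SIAM J.\ Comput.\ 48 (2019).

\bibitem{BaraniukDDW:08}
R.~Baraniuk, M.~Davenport, R.~DeVore, M.~Wakin,
A simple proof of the restricted isometry property for random matrices,
Constr.\ Approx.\ 28 (2008).

\bibitem{BourgainDFKK:11}
J.~Bourgain, S.~Dilworth, K.~Ford, S.~Konyagin, D.~Kutzarova,
Explicit constructions of RIP matrices and related problems,
Duke Math.\ J.\ 159 (2011).

\bibitem{Candes:08}
E.~J.~Cand\`es,
The restricted isometry property and its implications for compressed sensing,
C.\ R.\ Math.\ Acad.\ Sci.\ Paris 346 (2008).

\bibitem{ChoiLR:80}
M.-D.~Choi, T.-Y.~Lam, B.~Reznick,
Real zeros of positive semidefinite forms I,
Math.\ Z.\ 171 (1980).

\bibitem{DeVore:07}
R.~A.~DeVore,
Deterministic constructions of compressed sensing matrices,
J.\ Complexity 23 (2007).

\bibitem{DiakonikolasKS:17}
I.~Diakonikolas, D.~M.~Kane, A.~Stewart,
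Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures,
FOCS 2017.

\bibitem{DingKWB:21}
Y.~Ding, D.~Kunisky, A.~S.~Wein, A.~S.~Bandeira,
The average-case time complexity of certifying the restricted isometry property,
IEEE Trans.\ Inform.\ Theory 67 (2021).

\bibitem{Gamarnik:20}
D.~Gamarnik,
Explicit construction of RIP matrices is Ramsey-hard,
Comm.\ Pure Appl.\ Math.\ 73 (2020).

\bibitem{Grigoriev:01}
D.~Grigoriev,
Complexity of Positivstellensatz proofs for the knapsack,
Comput.\ Complexity 10 (2001).

\bibitem{JuditskyN:11}
A.~Juditsky, A.~Nemirovski,
On verifiable sufficient conditions for sparse signal recovery via $\ell_1$ minimization,
Math.\ Program.\ 127 (2011).

\bibitem{KoiranZ:14}
P.~Koiran, A.~Zouzias,
Hidden cliques and the certification of the restricted isometry property,
IEEE Trans.\ Inform.\ Theory 60 (2014).

\bibitem{KummerleM:26}
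C.~K\"ummerle, D.~G.~Mixon,
Explicit restricted isometries with $k=m^{2/3-o(1)}$,
arXiv:2611.14475.

\bibitem{Kunisky:20}
D.~Kunisky,
Positivity-preserving extensions of sum-of-squares pseudomoments over the hypercube,
arXiv:2009.07269.

\bibitem{KuniskyY:22}
D.~Kunisky, X.~Yu,
A degree 4 sum-of-squares lower bound for the clique number of the Paley graph,
arXiv:2211.02713.

\bibitem{LauriaPRT:17}
M.~Lauria, P.~Pudl\'ak, V.~R\"odl, N.~Thapen,
The complexity of proving that a graph is Ramsey,
Combinatorica 37 (2017).

\bibitem{MaW:15}
T.~Ma, A.~Wigderson,
Sum-of-squares lower bounds for sparse PCA,
NIPS 2015.

\bibitem{MohantyRX:19}
S.~Mohanty, P.~Raghavendra, J.~Xu,
Lifting sum-of-squares lower bounds: degree-2 to degree-4,
arXiv:1911.01411.

\bibitem{PotechinR:20}
A.~Potechin, G.~Rajendran,
Machinery for proving sum-of-squares lower bounds on certification problems,
preprint, 2020.

\bibitem{RaghavendraW:17}
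P.~Raghavendra, B.~Weitz,
On the bit complexity of sum-of-squares proofs,
ICALP 2017.

\bibitem{Rao:23}
S.~Rao,
Satisfying the restricted isometry property with the optimal number of rows and slightly less randomness,
arXiv:2311.07889.

\bibitem{Tao:07}
T.~Tao,
Open question: deterministic UUP matrices,
\textit{What's new} (blog), 2007.

\bibitem{WangBP:16}
T.~Wang, Q.~Berthet, Y.~Plan,
Average-case hardness of RIP certification,
NIPS 2016.

\bibitem{Weed:18}
J.~Weed,
Approximately certifying the restricted isometry property is hard,
IEEE Trans.\ Inform.\ Theory 64 (2018).

\bibitem{Wilson:82}
R.~M.~Wilson,
Incidence matrices of $t$-designs,
Linear Algebra Appl.\ 46 (1982).

\end{thebibliography}

\end{document}
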